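# Perturbed soliton of Davey–Stewartson II equation for all time: dispersion and blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotics of a perturbed lump of the focusing Davey–Stewartson II equation is proved on the whole interval of existence of the solution. The complex width of the lump changes linearly in time, to leading order. A nondegenerate perturbation makes the lump disperse unless one real condition holds; in that case the solution blows up at the rate $(T-t)^{-1}$. The proof rests on a solution formula that involves only the direct scattering problem. The formula also gives global existence and scattering for all data of mass below that of the lump, and for an open dense set of data in $L^2$.

**0. Introduction.** The focusing Davey–Stewartson II (DS-II) equation is a model for packets of surface waves [1]. It is integrable by the inverse scattering transform, and its solitons (lumps) correspond to exceptional points of a Dirac system in the plane [2].

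Gadyl'shin and Kiselev found that a nondegenerate perturbation removes the exceptional point of the lump [3], and Perry proved this rigorously [4]. These results concern the scattering data. For the solution itself, Gadyl'shin and Kiselev [5] constructed a formal asymptotics up to times $O(\varepsilon^{-1})$, where $\varepsilon$ is the size of the perturbation. Its principal term is a lump of unchanged width whose position drifts.

Computations indicate instead that a perturbed lump disperses or blows up [6]. Klein and Stoilov [7] conjectured that the blow-up has the lump profile and the rate $(T-t)^{-1}$.

To our knowledge, general global existence theorems are available only for small data [8, 9], and blow-up is known only for explicit solutions [10, 11]. Klein and Saut [12] point out that the sharp mass bound is unknown. The defocusing equation, which has no exceptional points, was solved in $L^2$ by Nachman, Regev and Tataru [13].

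In this work the perturbed lump is followed for as long as it exists. In the normalization of Section 1, the solution with data $(1+|z|^2)^{-1}+f$ has the principal term
$$
\frac{\bar\nu(t)\,e^{i\operatorname{Re}z^2/4t}}{|z+\mu(t)|^2+|\nu(t)|^2},\qquad \bar\nu(t)\approx1-4bt,\qquad b=\frac1\pi\int\frac{|z|^2f+\bar f}{(1+|z|^2)^2}\,dx\,dy
$$
for large $t$ (Theorem 3). The condition $b\ne0$ is the nondegeneracy condition of [5]. Hence the formula of [5] needs a correction of order one at $t\sim\varepsilon^{-1}$.

Theorem 4 decides between dispersion and blow-up. In particular, the lump multiplied by $1+\varepsilon$ blows up at $T\approx1/(4\varepsilon)$ with the conjectured rate. The solution formula is Theorem 1, and its consequences for large data are Theorem 2. Each statement is placed after its proof.

**1. Statement of the problem.** We take the equation in the form used in [5]:
$$
i\partial_tq+2(\partial^2+\bar\partial^2)q+(g+\bar g)q=0,\qquad \bar\partial g=\partial|q|^2 .
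$$
Write $\langle h\rangle=\pi^{-1}\int_{\mathbb C}h\,dx\,dy$. Let $Ph(\zeta)=\langle h/(\zeta-\cdot)\rangle$ be the inverse of $\bar\partial$, and let $\bar P$ be the conjugate operator. Both map $L^{4/3}$ to $L^4$. For $u=q/2$ the Cauchy problem reads
$$
iu_t+2(\partial^2+\bar\partial^2)u+8u\operatorname{Re}\partial P|u|^2=0,\qquad u(z,0)=u_0(z). \tag{1.1}
$$

Let $U(t)$ be the linear group. It satisfies the Strichartz estimates, in particular $\|U(t)u_0\|_{L^4_{t,z}}\lesssim\|u_0\|_2$. For $u_0\in L^2$, the Duhamel form of (1.1) has a unique maximal solution in $C([0,T);L^2)\cap L^4_{loc}([0,T);L^4)$, and its mass $\|u\|_2^2$ is conserved [8]. If $u\in L^4(\mathbb R_+\times\mathbb C)$, then $u$ *scatters*: $U(-t)u(t)$ converges in $L^2$ as $t\to\infty$. Negative times are covered by the symmetry $u\mapsto\bar u(z,-t)$.

Translation, dilation, phase rotation and a Galilean transformation reduce every lump to the stationary solution
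$$
Q=(1+|z|^2)^{-1},\qquad\|Q\|_2^2=\pi .
$$
Put $r=1+|z|$. The perturbed data are
$$
u_0=Q+f,\qquad f=c_0Q+h,\qquad \|f\|:=|c_0|+\sup r^3|h|\le\varepsilon , \tag{1.2}
$$
where $c_0\in\mathbb C$. This class contains the smooth compactly supported perturbations of [3–5].

We use the quaternions $\mathbb H$ in the form
$$
[a,b]=\begin{pmatrix}a&b\\-\bar b&\bar a\end{pmatrix},\qquad [a,b][c,d]=[ac-b\bar d,\ ad+b\bar c].
$$
For $w\in L^2$ set
$$
W=[0,w],\quad G=\operatorname{diag}(P,\bar P),\quad H_w=\operatorname{diag}(\bar\partial,\partial)-W,\quad K_w=Pw\bar P\bar w .
$$
The operator $H_w:GL^{4/3}\to L^{4/3}$ acts on columns or, equivalently, on $\mathbb H$-valued functions. The map $h\mapsto P(wh)$ is compact on $L^4$, as one sees by approximating $w$ by test functions. By duality $WG$ is compact on $L^{4/3}$, so $H_w$ is Fredholm of index zero.

A *zero mode* is a nonzero solution $\psi\in L^4$ of
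$$
\bar\partial\psi_1=w\psi_2,\qquad\partial\psi_2=-\bar w\psi_1 . \tag{1.3}
$$
Elimination of $\psi_2$ shows that there is no zero mode exactly when $1+K_w$ is invertible on $L^4$. It also bounds $H_w^{-1}$ in terms of $\|w\|_2$ and $\|(1+K_w)^{-1}\|$. Integration by parts gives
$$
\langle\Xi_1^tH_w\Xi_2\rangle=-\langle(H_{\bar w}\Xi_1)^t\,\Xi_2\rangle . \tag{1.4}
$$

For $w\in L^2\cap L^{4/3}$ without zero modes, the scattering data are
$$
S=[A,s]=\langle W\rangle+\langle WH_w^{-1}W\rangle . \tag{1.5}
$$
The same elimination gives
$$
s=s[w]=\langle w\rangle+\big\langle\bar w\,(\bar Pw)\,(1+K_w)^{-1}Pw\big\rangle . \tag{1.6}
$$

We apply these definitions to the family
$$
w=Eu_0,\qquad E=E_{k,\sigma}(\zeta)=\exp\{k\zeta-\overline{k\zeta}+i\sigma\operatorname{Re}\zeta^2\},\qquad(k,\sigma)\in\mathbb C\times\mathbb R ,
$$
and write $s(k,\sigma)=s[Eu_0]$. The usual scattering problem is the case $\sigma=0$. A point $(k,\sigma)$ is *exceptional* if $Eu_0$ has a zero mode.

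**2. Solvability of scattering problem.**

*Uniform bounds.* As $|k|+|\sigma|\to\infty$, $E$ tends weak-$*$ to zero, by the dispersive estimate and the Riemann–Lebesgue lemma. We claim that $\|K_{Eu_0}\|\to0$.

Take a sequence $E_n$ of such functions and a bounded sequence $h_n$ in $L^4$. By compactness, a subsequence of $\bar P(\bar u_0\bar E_nh_n)$ converges in $L^4$ to some $h$. Since $E_nh\rightharpoonup0$, compactness also gives $P(u_0E_nh)\to0$. This proves the claim.

The operator $K_{Eu_0}$ is continuous in $(k,\sigma)$. It is locally Lipschitz in $u_0$, uniformly in $(k,\sigma)$. Hence we have:

**Lemma 1.** *The exceptional set of $u_0\in L^2$ is compact. On a closed set disjoint from it, $(1+K_{Eu})^{-1}$ is uniformly bounded for all $u$ in an $L^2$-neighborhood of $u_0$.*

The function $s_0(k,\sigma)=\langle Eu_0\rangle$ is a Fourier transform in $k$, with $\|s_0(\cdot,\sigma)\|_2=\|u_0\|_2$. Let $M$ be the Hardy–Littlewood maximal operator, and put $m=Ms_0(\cdot,\sigma)(k)$. Corollary 2.2 of [13] states that, for $w=Eu_0$ with $u_0\in L^2$,
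$$
|Pw|\lesssim(m\,Mw)^{1/2},\qquad\|Pw\|_4^2\lesssim m\|u_0\|_2 . \tag{2.1}
$$
By conjugation the same holds for $\bar Pw$. So (1.6) makes sense for $u_0\in L^2$ at almost every nonexceptional $k$. Hölder's inequality and the resolvent identity give
$$
|s|\le Cm,\qquad|s-s'|\le C\big(M(s_0-s_0')+\|u_0-u_0'\|_2\,(m+m')\big). \tag{2.2}
$$
Here primes refer to a second datum, and $C$ depends only on the masses and the norms of $(1+K)^{-1}$.

*The mass bound.* Let $w$ and a solution $\psi$ of (1.3) be smooth, and put $\rho=|\psi|^2$. From (1.3),
$$
\bar\partial\rho=\psi_1\overline{\partial\psi_1}+\bar\psi_2\bar\partial\psi_2,\qquad
\partial\bar\partial\rho=|\partial\psi_1|^2+|\bar\partial\psi_2|^2-|w|^2\rho .
$$
By the Cauchy–Schwarz inequality, $\partial\bar\partial\log\rho\ge-|w|^2$ where $\rho>0$. Thus, for $w=O(r^{-2})$, the function
$$
\log\rho(\zeta)+\big\langle|w|^2\log|\zeta-\cdot|^2\big\rangle \tag{2.3}
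$$
is subharmonic. If $\psi\not\equiv0$, it cannot tend to $-\infty$ at infinity. Therefore
$$
\psi\not\equiv0,\quad\psi=O(r^{-\beta})\quad\Longrightarrow\quad\|w\|_2^2\ge\pi\beta . \tag{2.4}
$$
For positive $w$ and $\beta=1$, this is a planar form of Bär's eigenvalue bound on the sphere [14].

For any $w\in L^2$ write $w=\chi\alpha^2$, with $|\chi|=1$ and $\alpha\ge0$. The operator $B=\alpha P\alpha$ is compact on $L^2$, and $B^*=-\alpha\bar P\alpha$. We claim that
$$
\|B\|^2\le\|w\|_2^2/\pi . \tag{2.5}
$$
By continuity in $\alpha\in L^4$ and homogeneity, we may assume $\alpha\in C_0^\infty$ and $\|B\|=1$. Take $h\neq0$ with $BB^*h=h$. Then
$$
\psi=(P\alpha B^*h,\ -\bar P\alpha h) \tag{2.6}
$$
is a zero mode for $\alpha^2$, with $\alpha\psi_1=h$. It is smooth and $O(r^{-1})$, so (2.4) proves (2.5).

Since $K_w^n=(-1)^nP\alpha(\chi B^*\bar\chi B)^{n-1}\chi B^*\bar\chi\alpha$, the Neumann series gives:

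**Lemma 2.** *If $\|w\|_2^2<\pi$, then $\|(1+K_w)^{-1}\|\lesssim(\pi-\|w\|_2^2)^{-1}$.*

*The lump.* Fix $0<\gamma<1$ for the rest of the paper. The matrix $\Psi_0=Q[\bar\zeta,-1]$ satisfies $H_Q\Psi_0=0$. The identity
$$
\zeta Ph-P(\zeta h)=\langle h\rangle \tag{2.7}
$$
and its conjugate show that
$$
|F|\le r^{-2-\gamma}\quad\Longrightarrow\quad GF=\Psi_0\langle F\rangle+O(r^{-1-\gamma}). \tag{2.8}
$$
A zero mode $\psi=G[0,Q]\psi$ of $Q$ is $O(r^{-1})$ by Hölder's inequality. By (2.8), $\psi-\Psi_0c=O(r^{-1-\gamma})$ for a constant vector $c$, and (2.4) forces $\psi=\Psi_0c$. This recovers the kernel found in [3, 4].

Suppose now that $EQ$ has a zero mode $\psi$. Put $\alpha=Q^{1/2}$ and $h_j=\alpha\psi_j$. Then $h_1=BEh_2$ and $h_2=B^*\bar Eh_1$, while $\|B\|\le1$. Both steps must preserve the norm, so $BB^*$ fixes both $h_1$ and $\bar Eh_1$.

By (2.6), each of these two functions has the form $\alpha Q(c_1\bar\zeta+c_2)$. Hence $E$ is a rational function of $\zeta$ of modulus one, that is, a constant.

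**Lemma 3.** *The only exceptional point of $Q$ is $(0,0)$. The $\mathbb H$-valued kernel of $H_Q$ is $\Psi_0\mathbb H$.*

*Generic data.* We first show that a zero mode $\psi$ of any $w\in L^2$ is nonzero almost everywhere. Take a disc $\Omega$ on which $w$ has small norm, and $w_n\in C_0^\infty(\Omega)$ tending to $w$ in $L^2(\Omega)$. The functions $(1-GW_n)^{-1}(1-G1_\Omega W)\psi$ are smooth solutions for $w_n$ in $\Omega$, and they tend to $\psi$ in $L^4(\Omega)$.

The corresponding functions (2.3) are subharmonic in $\Omega$, with positive parts bounded in $L^1$. Such a sequence either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{loc}$ [15, Theorem 4.1.9]. So either $\psi=0$ a.e. in $\Omega$ or $\psi\ne0$ a.e. in $\Omega$. The plane is connected, and the assertion follows.

Let $H_w$ have a nontrivial kernel. By (1.4) we can choose nonzero $\mathbb H$-valued functions $\Psi,\Phi\in L^4$ with $H_w\Psi=0$ and $H_{\bar w}\Phi^t=0$. We claim that the real-linear map
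$$
L^2\ni h\mapsto\langle\Phi[0,h]\Psi\rangle\in\mathbb H \tag{2.9}
$$
is onto. Otherwise $\operatorname{tr}\langle c\Phi[0,h]\Psi\rangle=0$ for some $c\in\mathbb H\setminus0$ and all $h$. Write $\Psi=[\psi_1,-\bar\psi_2]$ and $c\Phi=[\phi_1,\phi_2]$, so that
$$
\Psi c\Phi=[p_1,p_2]=[\psi_1\phi_1+\bar\psi_2\bar\phi_2,\ \psi_1\phi_2-\bar\psi_2\bar\phi_1].
$$
The assumption means that $p_2=0$. The equations for $\psi$ and $\phi$ give $\bar\partial p_1=\bar wp_2-w\bar p_2=0$. Since $p_1\in L^2$, it vanishes. Then $|\psi||\phi|=0$ a.e., a contradiction.

Let $\Pi$ be a projection onto the range of $H_w$, and fix a closed complement of the kernel. For $w'$ near $w$, the equation $\Pi H_{w'}\Psi'=0$ has a unique solution with $\Psi'-\Psi$ in this complement.

The smooth function $\mathcal F(w')=-\langle\Phi H_{w'}\Psi'\rangle$ has derivative (2.9) at $w$, so it is a submersion near $w$. It vanishes whenever $\dim\ker H_{w'}=\dim\ker H_w$, because then $\ker H_{w'}=\ker\Pi H_{w'}$. By separability, the zero sets of countably many such $\mathcal F$ cover all potentials with zero modes.

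Put $Y=r^{-2}L^2$. The map $(u_0,k,\sigma)\mapsto Eu_0$ is $C^1$ from $Y\times\mathbb R^3$ to $L^2$, and its derivative has dense range. Each equation $\mathcal F(Eu_0)=0$ therefore defines a $C^1$ submanifold of codimension 4. Its projection to $Y$ is Fredholm of index $3-4=-1$, and has meagre image by the Sard–Smale theorem [16]. Since $Y$ is dense in $L^2$, this and Lemma 1 give:

**Lemma 4.** *The data without exceptional points form an open dense subset of $L^2$.*

**3. Solution formula for Cauchy problem.** Put
$$
\sigma=\frac1{4t},\qquad k=-i\sigma z .
$$
The linear solution is $U(t)u_0=\sigma e^{i\sigma\operatorname{Re}z^2}s_0(k,\sigma)$. We show that the nonlinear solution is
$$
u(z,t)=\sigma e^{i\sigma\operatorname{Re}z^2}s(-i\sigma z,\sigma). \tag{3.1}
$$
The algebra combines the $\bar\partial$-dressing method [17] with the pseudo-conformal symmetry used in [10].

Let $T_*$ be the least $t>0$ for which some point $(k,1/4t)$ is exceptional, with $T_*=\infty$ if there is none. Fix $t_1<T_*$. For $0<t\le t_1$, Lemma 1 and (2.2) show that the function (3.1) obeys
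$$
|u(z,t)|\le C\,M(U(t)u_0)(z). \tag{3.2}
$$
Hence $u\in L^\infty_tL^2_z\cap L^4_{t,z}$. By the second inequality in (2.2), $u$ depends on $u_0\in L^2$ in a locally Lipschitz way in this norm. The Duhamel equation is preserved under convergence in this norm, so it suffices to treat $u_0\in C_0^\infty$.

Allow the more general potential $w=u_0\exp\{k\zeta+y\zeta^2-\overline{k\zeta}-\overline{y\zeta^2}\}$ with complex $y$. Our case is $y=i\sigma/2$. Set
$$
\mathcal T=W+WH_w^{-1}W,\qquad Z=\operatorname{diag}(\zeta,\bar\zeta),\qquad S^{ij}=\langle Z^i\mathcal TZ^j\rangle .
$$
These moments are smooth in $(k,y)$ wherever $H_w$ is invertible, and $S^{00}=[A,s]$.

Let $\Pi_1=\operatorname{diag}(1,0)$ and $\Pi_2=\operatorname{diag}(0,1)$. The derivatives of $W$ in $k,y,\bar k,\bar y$ equal $XW-WX$ with $X=Z\Pi_1$, $Z^2\Pi_1$, $Z\Pi_2$, $Z^2\Pi_2$ respectively. The corresponding derivative of $\mathcal T$ is
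$$
(1+\mathcal TG)(XW-WX)(1+G\mathcal T)=X\mathcal T-\mathcal TX-\mathcal T(XG-GX)\mathcal T .
$$
We use (2.7) and $\zeta^2Ph-P(\zeta^2h)=\zeta\langle h\rangle+\langle\zeta h\rangle$ to obtain
$$
\begin{aligned}
\partial_kS^{ij}&=\Pi_1S^{i+1,j}-S^{i,j+1}\Pi_1-S^{i0}\Pi_1S^{0j},\\
\partial_yS^{00}&=\Pi_1S^{20}-S^{02}\Pi_1-S^{01}\Pi_1S^{00}-S^{00}\Pi_1S^{10}.
\end{aligned}
$$
The same formulas hold for $\partial_{\bar k},\partial_{\bar y}$ with $\Pi_2$. In entries they give $A_{\bar k}=|s|^2$ and
$$
\begin{aligned}
s_k&=S^{10}_{12}-As,& s_{\bar k}&=-S^{01}_{12}-\bar As,\\
A_k&=S^{10}_{11}-S^{01}_{11}-A^2,&\overline{A_k}&=S^{10}_{22}-S^{01}_{22}-\bar A^2,\\
\partial_kS^{10}_{12}&=S^{20}_{12}-S^{10}_{11}s,&\partial_{\bar k}S^{01}_{12}&=-S^{02}_{12}-S^{01}_{22}s,\\
s_y&=S^{20}_{12}-S^{01}_{11}s-AS^{10}_{12},& s_{\bar y}&=-S^{02}_{12}-S^{10}_{22}s-\bar AS^{01}_{12}.
\end{aligned}
$$
Thus $s_y=s_{kk}+2A_ks$ and $-s_{\bar y}=s_{\bar k\bar k}+2\overline{A_k}s$. Since $s_\sigma=\frac i2(s_y-s_{\bar y})$, the chain rule applied to (3.1) yields
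$$
iu_t+2(u_{zz}+u_{\bar z\bar z})=-2\sigma^3e^{i\sigma\operatorname{Re}z^2}(2is_\sigma+s_{kk}+s_{\bar k\bar k})=8\sigma^2u\operatorname{Re}A_k .
$$

The function $\mathcal A=-i\sigma A(-i\sigma z,\sigma)$ satisfies $\mathcal A_{\bar z}=|u|^2$ and $\mathcal A_z=-\sigma^2A_k$. For fixed $t$, both $\mathcal A$ and $u$ are bounded by (1.5), and $u\in L^2$. By Liouville's theorem $\mathcal A-P|u|^2$ is constant in $z$. So $u$ solves the equation (1.1) for $t>0$.

It remains to check the initial value. For $\sigma\ge1$, the decay of $U(t)u_0$ gives $|s_0(k,\sigma)|\lesssim\sigma^{-1}(1+|k|/\sigma)^{-3}$. Hence $\|Pw\|_\infty\lesssim\sigma^{-1/2}$ by (2.1). The Hausdorff–Young inequality gives
$$
\|Pw\|_3\lesssim\big\||k-\cdot|^{-1}s_0\big\|_{3/2}\lesssim\sigma^{-2/3}.
$$
Interpolating, $\|Pw\|_4\lesssim\sigma^{-5/8}$, and likewise for $\bar Pw$. By (1.6), $\|u(t)-U(t)u_0\|_\infty\lesssim t^{1/4}$.

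So $u(t)\rightharpoonup u_0$ in $L^2$. The nonlinear term lies in $L^{4/3}_{t,z}$. By the Strichartz estimates and uniqueness for the linear equation, $u$ belongs to $C([0,t_1];L^2)$ and satisfies the Duhamel equation. We have proved:

**Theorem 1.** *For every $u_0\in L^2$ we have $T\ge T_*$, and the solution of (1.1) is given by (3.1) for $0<t<T_*$. If there are no exceptional points with $\sigma\ge0$, then (3.2) holds for all $t>0$ with one constant, and the solution scatters.*

Together with Lemmas 2 and 4 this gives:

**Theorem 2.** *(i) If $\|u_0\|_2^2<\pi$, that is, $\|q(\cdot,0)\|_2^2<4\pi$, then the solution is global and scatters, and $\|u\|_{L^4_{t,z}}\lesssim\|u_0\|_2/(\pi-\|u_0\|_2^2)$.*

*(ii) The solution is global and scatters for all data in an open dense subset of $L^2$.*

The threshold in (i) is sharp, since Ozawa's blow-up solution [10] has the mass of the lump.

**4. Asymptotics of scattering data near exceptional point.** From now on $u_0$ has the form (1.2) and $\sigma\ge0$. Put
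$$
\mathcal N=\{|k|\le\varrho,\ 0\le\sigma\le\varrho^2\},\qquad\eta=\varepsilon+(|k|+\sigma^{1/2})^{1-\gamma}.
$$
We first fix a small $\varrho$ and then take $\varepsilon$ small. By Lemmas 1 and 3, $(1+K_w)^{-1}$ and $H_w^{-1}$ are uniformly bounded outside $\mathcal N$. Inside $\mathcal N$,
$$
|E-1|\lesssim\eta r^{1-\gamma},\qquad|w-Q|\lesssim\eta r^{-1-\gamma}. \tag{4.1}
$$

As in [3–5], we reduce the problem to the kernel of $H_Q$. Choose a real radial $v\in C_0^\infty$ with $\langle vQ\rangle=1$. Put $V=[0,v]$ and $\Phi_0=\Psi_0^t=Q[\bar\zeta,1]$. Then $\langle V\Psi_0\rangle=1$ and $\langle\Phi_0V\rangle=-1$. Consider the map
$$
(F,c)\mapsto\big(H_wGF-Vc,\ \langle VGF\rangle\big), \tag{4.2}
$$
where $c\in\mathbb H$ and $F$ is $\mathbb H$-valued, either in $L^{4/3}$ or in $r^{-2-\gamma}L^\infty$.

For $w=Q$ this map is a compact perturbation of the identity in both spaces. In the second space this follows from (2.8) and the Arzelà–Ascoli theorem. The map is also injective: pairing with $\Phi_0$ gives $c=0$, and then Lemma 3 gives $F=0$.

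By (4.1), the map for $w$ differs from the map for $Q$ by $O(\eta)$ in both norms. So it is invertible, and there are unique $\Psi_w$ and $L_w\in\mathbb H$ with
$$
H_w\Psi_w=VL_w,\qquad\langle V\Psi_w\rangle=1 . \tag{4.3}
$$
Put $\Phi_w=\Psi_{\bar w}^t$, so that $\langle\Phi_wV\rangle=-1$. By (2.8), there are constants $c,c'=O(\eta)$ such that
$$
\Psi_w=\Psi_0(1+c)+O(\eta r^{-1-\gamma}),\qquad\Phi_w=(1+c')\Phi_0+O(\eta r^{-1-\gamma}). \tag{4.4}
$$

Identity (1.4) gives $\langle\Phi_wH_w\Xi\rangle=L_{\bar w}^t\langle V\Xi\rangle$. Taking $\Xi=\Psi_w$ and then $\Xi=\Psi_{w'}$, we find
$$
L_{\bar w}=-L_w^t,\qquad L_w-L_{w'}=\langle\Phi_w(W-W')\Psi_{w'}\rangle . \tag{4.5}
$$
The same identity shows that the solution of $H_w\Xi-Vc=F$, $\langle V\Xi\rangle=0$ has $c=\langle\Phi_wF\rangle$. Write this solution as $\Xi=R_wF$. The operator $R_w:L^{4/3}\to L^4$ is uniformly bounded. Hence $(k,\sigma)\in\mathcal N$ is exceptional exactly when $L_w=0$, and otherwise
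$$
H_w^{-1}F=R_wF-\Psi_wL_w^{-1}\langle\Phi_wF\rangle . \tag{4.6}
$$
By (4.1) and (4.4), $\langle W\Psi_w\rangle=1+O(\eta)$ and $\langle\Phi_wW\rangle=-1+O(\eta)$. So (1.5) becomes
$$
S=\langle W\rangle+L_w^{-1}+O\big(1+\eta|L_w|^{-1}\big). \tag{4.7}
$$

We now compute $L=L_w$. Define
$$
\ell(h)=\langle\Phi_0[0,h]\Psi_0\rangle=\big[\langle Q^2\bar\zeta(h-\bar h)\rangle,\ \langle Q^2(|\zeta|^2h+\bar h)\rangle\big],\qquad[a,b]=\ell(f). \tag{4.8}
$$
From (4.4) and (4.5), with $\eta$ the larger of its two values,
$$
L_w-L_{w'}=\ell(w-w')+O\big(\eta|\ell(w-w')|+\eta\|w-w'\|_\infty\big). \tag{4.9}
$$
The norm $\|w-w'\|_\infty$ is $O(\|\Delta f\|+|\Delta k|+|\Delta\sigma|)$, where $\Delta$ denotes an increment.

The weights in $\ell$ are $O(r^{-2})$, and $\ell((k\zeta-\overline{k\zeta})Q)=[k,0]$ because $\langle|\zeta|^2Q^3\rangle=\frac12$. Thus (4.1) and (4.9) give the increments of $L$ when only $f$, or only $k$, is varied:
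$$
\Delta L=\ell(\Delta f)+O(\eta\|\Delta f\|),\qquad\Delta L=[\Delta k,0]+O(\eta|\Delta k|). \tag{4.10}
$$

The dependence on $\sigma$ needs more care. Since $|\zeta|^2Q^3=Q^2-Q^3$, we can write
$$
\ell(Eu_0)=[0,(1+c_0)J]+\ell',\qquad J=\langle Q^2E\rangle .
$$
Here $\ell'$ consists of integrals of $E$ and $\bar E$ against $Q^3$, $\bar\zeta Q^3$, and weights of size $O(\varepsilon r^{-5})$. The first two weights are orthogonal to $\operatorname{Re}\zeta^2$. So $\partial_\sigma\ell'=O(\eta)$ by (4.1).

For $J$ we use $Q^2=\int_0^\infty pe^{-p(1+|\zeta|^2)}dp$ and evaluate the Gaussian integral:
$$
J=\int_0^\infty\frac{p\,e^{-p-N}}{\sqrt{p^2+\sigma^2}}\,dp,\qquad N=\frac{(\operatorname{Im}k)^2}{p-i\sigma}+\frac{(\operatorname{Re}k)^2}{p+i\sigma}.
$$
For $\sigma>0$ we have $\operatorname{Re}N\ge0$, $|N|\le|k|^2/\sigma$ and $|\partial_\sigma N|\le|k|^2/(p^2+\sigma^2)$. Also $\int_0^\infty p\sigma(p^2+\sigma^2)^{-3/2}dp=1$. Therefore
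$$
\partial_\sigma J=-1+O\big(\sigma|\log\sigma|+|k|^2/\sigma\big). \tag{4.11}
$$
When only $\sigma$ is varied, and $\sigma_-$ is its smaller value, (4.9) now gives
$$
\Delta L=[0,-\Delta\sigma]+O\big((\eta+|k|^2/\sigma_-)|\Delta\sigma|\big). \tag{4.12}
$$
For $k=0$ the quotient is absent, and (4.12) extends to $\sigma_-=0$ by continuity.

Start from $L_Q=0$ and vary first $f$, then $\sigma$, then $k$. Thus, throughout $\mathcal N$,
$$
L=[L_1,L_2]=[k+a,\ b-\sigma]+O\big(\eta\,(\varepsilon+|k|+\sigma)\big). \tag{4.13}
$$

**5. Asymptotics of perturbed lump.** Put $t_0=1/(4\varrho^2)$ and $\omega=(\varepsilon+t^{-1/2})^{1-\gamma}$. By (4.10) and (4.13), for each $\sigma\le\varrho^2$ the map $k\mapsto k-L_1(k,\sigma)$ is a contraction of the disc $|k|\le\varrho$. Let $\kappa(\sigma)$ be its fixed point, and put $\lambda(\sigma)=-L_2(\kappa,\sigma)$. Both functions are continuous, and
$$
|\kappa+a|+|\lambda-\sigma+b|\lesssim\omega(\varepsilon+\sigma),\qquad L=[k-\kappa,-\lambda]+O(\eta|k-\kappa|). \tag{5.1}
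$$
The exceptional points with $\sigma\ge0$ are exactly the points $(\kappa(\sigma),\sigma)$ with $\lambda(\sigma)=0$. By (4.13) they satisfy $|k|+\sigma\lesssim\varepsilon$, so $T_*\gtrsim1/\varepsilon$.

For $t_0\le t<T_*$ put
$$
s_*=\frac{\lambda}{|k-\kappa|^2+|\lambda|^2},\qquad D=|k-\kappa|+|\lambda| .
$$
Since $\eta\lesssim\omega+D^{1-\gamma}$, formulas (4.7) and (5.1) give
$$
|s-s_0-s_*|\lesssim\omega D^{-1}+D^{-\gamma}\qquad(|k|\le\varrho). \tag{5.2}
$$
For $|k|>\varrho$ the left side is $O(1)$ by (1.5). As $|\lambda|^{1-\gamma}\lesssim\omega$, it follows that
$$
\|s-s_0-s_*\|_\infty\lesssim\omega/|\lambda| . \tag{5.3}
$$

For the $L^2$ estimate we bound $\int|s-s_*||s_*|$ in three parts.

- The region $|k|>\varrho$ contributes $O(|\lambda|)$, by the Cauchy–Schwarz inequality.
- The right side of (5.2) contributes $O(\omega+|\lambda|^{1-\gamma})$.
- With $p=2/(2-\gamma)$, the term $s_0$ contributes at most $\|s_0\|_{p'}\|s_*\|_p\lesssim\|u_0\|_p|\lambda|^{1-\gamma}$.

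Conservation of mass gives $\|s\|_2^2=\pi+O(\varepsilon)$, and $\|s_*\|_2^2=\pi$. Therefore
$$
\|s-s_*\|_2^2=\|s\|_2^2-\pi-2\operatorname{Re}\int(s-s_*)\bar s_*\lesssim\omega . \tag{5.4}
$$

Set $\mu=-i\kappa/\sigma$ and $\bar\nu=\lambda/\sigma$. The transformation (3.1) is an isometry of $L^2$, and it takes $s_*$ to
$$
u_{as}(z,t)=\frac{\bar\nu(t)\,e^{i\operatorname{Re}z^2/4t}}{|z+\mu(t)|^2+|\nu(t)|^2}.
$$
If $T_*<\infty$, then $\nu(t)\to0$ as $t\to T_*$. By (5.4), a fixed part of the mass of $u$ concentrates at the point $-\mu(T_*)$. So $u(t)$ has no limit in $L^2$, and $T=T_*$.

For early times we compare $u$ with the solution $Q$. Let $\sigma\ge C_1\varepsilon$ with $C_1$ large. By (4.6) and (4.13), $\|H_w^{-1}\|\lesssim(|k|+\sigma)^{-1}$ in $\mathcal N$ for both data. The resolvent identity in (1.5) gives there
$$
s[Eu_0]-s[EQ]=\langle Ef\rangle+O\big(\varepsilon(|k|+\sigma)^{-2}\big).
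$$
Outside $\mathcal N$ we use (2.2). Integration in $k$ gives $\|u(t)-Q\|_2\lesssim\varepsilon(1+t)$. For $\sigma<C_1\varepsilon$ this bound follows from conservation of mass. We have proved the main result.

**Theorem 3.** *For each $0<\gamma<1$ there are $\varepsilon_0,t_0,C>0$ with the following property. Let $u_0$ satisfy (1.2) with $\varepsilon\le\varepsilon_0$, let $a,b$ be given by (4.8), and let $\omega=(\varepsilon+t^{-1/2})^{1-\gamma}$. Then there are continuous functions $\mu,\nu$ on $[t_0,\infty)$ with*
$$
|\mu(t)-4iat|+|\bar\nu(t)-(1-4bt)|\le C\omega\,(1+\varepsilon t).
$$
*The lifespan $T$ of the solution is the first zero of $\nu$, and $T=\infty$ if there is none. Moreover $T\ge1/(C\varepsilon)$, and*
$$
\|u(t)-Q\|_2\le C\varepsilon(1+t)\qquad(0\le t<T),
$$
$$
\|u(t)-u_{as}(t)\|_2\le C\omega^{1/2},\qquad\|u(t)-u_{as}(t)-U(t)u_0\|_\infty\le\frac{C\omega}{|\nu(t)|}\qquad(t_0\le t<T).
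$$

Using $Q$ for $t\le\varepsilon^{-4/5}$ and $u_{as}$ afterwards, we obtain an $L^2$ error $O(\varepsilon^{(1-\gamma)/5})$ on the whole lifespan.

The constant $Q_1$ of [5] is a multiple of $\bar b$. The change of width, which is absent in [5], comes from (4.11). Expanding the quadratic exponential to first order, as is done in [5], would give zero in place of $-1$ after angular integration. The integral produced by that expansion does not converge absolutely.

It remains to decide whether $\nu$ vanishes. Let $f=\varepsilon f_1$ with $f_1$ fixed, $\ell(f_1)=[a_1,b_1]$ and $b_1\ne0$. Constants may now depend on $f_1$. Put $\delta=\varepsilon^{(1-\gamma)/2}$. All zeros of $L$ lie in a region $|k|+\sigma\lesssim\varepsilon$, where the error in (4.13) is $O(\delta\varepsilon)$.

If $b_1\notin(0,\infty)$, then $|\varepsilon b_1-\sigma|\gtrsim\varepsilon$ for all $\sigma\ge0$. So $L$ has no zeros, and Theorem 1 gives scattering.

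Let $b_1>0$. Since $\ell(-6iQ^2)=[0,i]$, we consider the family
$$
f=\varepsilon(f_1-6i\theta Q^2),\qquad-1\le\theta\le1 . \tag{5.5}
$$
Use $X=[k+\varepsilon a_1,\ \varepsilon b_1-\sigma+i\varepsilon\theta]$ as a coordinate for $(k,\sigma,\theta)$. By (4.13), every zero of $L$ lies in the ball $|X|\le\frac\varepsilon2\min(1,b_1)$, and $L-X=O(\delta\varepsilon)$ in this ball. There $|k|^2/\sigma=O(\varepsilon)$, so (4.10) and (4.12) show that $L-X$ has Lipschitz constant $O(\delta)$.

By the contraction principle, $L$ has exactly one zero $(\kappa_*,\sigma_*,\theta_*)$. It satisfies $\sigma_*=\varepsilon b_1(1+O(\delta))$ and $\theta_*=O(\delta)$.

For $\theta=\theta_*$ and $\sigma_*\le\sigma\le2\sigma_*$, the same Lipschitz bound gives
$$
[0,-\lambda]=[\kappa-\kappa_*,\ \sigma_*-\sigma]+O\big(\delta(|\kappa-\kappa_*|+\sigma-\sigma_*)\big).
$$
Hence $\lambda=(\sigma-\sigma_*)(1+O(\delta))$, that is, $\bar\nu=(1-t/T)(1+O(\delta))$. The Gaussian representation $Q=\int_0^\infty e^{-p(1+|\zeta|^2)}dp$ gives $\|U(t)u_0\|_\infty\lesssim\sigma|\log\sigma|=O(\delta)$ for these times. So Theorem 3 determines the amplitude of $u$.

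Suppose finally that $f_1(i\zeta)=\overline{f_1(\zeta)}$, and take $\theta=0$, $k=0$. Then $w(i\zeta)=\bar w(\zeta)$. If $[\psi,\varphi]$ solves (4.3) for $w$, then $[i\psi(i\zeta),\varphi(i\zeta)]$ solves it for $w(i\zeta)$, with $[iL_1,L_2]$ in place of $L$. By (4.5), $L_{\bar w}=[-L_1,\bar L_2]$.

Thus $L_1(0,\sigma)=0$ and $L_2(0,\sigma)$ is real. By (4.13), $L_2$ changes sign between $\sigma=\varepsilon b_1/2$ and $\sigma=2\varepsilon b_1$. Hence $\theta_*=0$. We arrive at the following alternative.

**Theorem 4.** *Let $\|f_1\|\le1$ and $b_1=\langle Q^2(|z|^2f_1+\bar f_1)\rangle\ne0$. Let $\varepsilon>0$ be sufficiently small, and put $\delta=\varepsilon^{(1-\gamma)/2}$.*

*(i) If $b_1$ is not a positive real number, then the solution with data $Q+\varepsilon f_1$ exists for all $t>0$ and scatters.*

*(ii) If $b_1>0$, then exactly one member $\theta=\theta_*$ of the family (5.5) blows up at a positive time, and $\theta_*=O(\delta)$. All other members exist for all $t>0$ and scatter. For $\theta=\theta_*$,*
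$$
T=\frac{1+O(\delta)}{4\varepsilon b_1},\qquad\|u(t)\|_\infty=\big(1+O(\delta)\big)\frac{T}{T-t}\qquad(T/2\le t<T).
$$

*(iii) If $b_1>0$ and $f_1(iz)=\overline{f_1(z)}$, then $\theta_*=0$. In particular, the data $Q+\varepsilon f_1$ lead to blow-up for every real radial $f_1$ with $\int Qf_1>0$. The data $(1+\varepsilon)Q$ lead to blow-up at $T=(1+O(\delta))/(4\varepsilon)$.*

Theorem 3 also covers degenerate perturbations, $b_1=0$, but for these we have not determined whether $\nu$ vanishes.
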